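\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\curl}{curl}

\title{A universal power-law lower bound in the planar XY model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
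We study the XY model on an arbitrary doubly periodic planar graph, with no reflection or
rotation symmetry. Whenever its two-point function does not decay exponentially, we show that
it decays with exponent exactly $1/(2\pi\varrho)$, where $\varrho$ is the spin stiffness, and
that $\varrho\ge2/\pi$. The exponent is therefore at most $1/4$ in the whole
Berezinskii--Kosterlitz--Thouless phase, including the critical point. We also show that it is
strictly decreasing in the inverse temperature, at an explicit rate. The proof is based on
correlation inequalities and involves no expansion.
\end{abstract}

\maketitle

\section{Introduction and main result}

Let $\Gamma=(V,E)$ be a connected graph drawn in the plane with piecewise smooth noncrossing
edges, and let $J=(J_e)_{e\in E}$ be positive coupling constants. We assume that both are
invariant under a lattice of translations with fundamental parallelogram $T$, and that there are
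finitely many orbits of edges. The \emph{XY model} on a finite subgraph $G$ at inverse
temperature $\beta>0$ is the law of spins $\sigma_v=e^{i\theta_v}$ with density proportional to
\[
 \exp\Big(\beta\sum_{vv'\in E(G)}J_{vv'}\cos(\theta_v-\theta_{v'})\Big).
\]
Its \emph{two-point function} $\langle\sigma_a\bar\sigma_b\rangle_{G,\beta}$ increases with $G$
and $\beta$ by the Ginibre inequality~\cite{Gin}. We denote its limit as $G\nearrow\Gamma$ by
$\langle\sigma_a\bar\sigma_b\rangle_{\Gamma,\beta}$.

The theory of Berezinskii~\cite{Ber}, Kosterlitz and Thouless~\cite{KT}, and Nelson and
Kosterlitz~\cite{NK} predicts that on every lattice this function decays either exponentially or
as a power of the distance. The power should be determined by the spin stiffness and should
never exceed $1/4$. McBryan and Spencer~\cite{MS} proved a power-law upper bound, and Fr\"ohlich
and Spencer~\cite{FS} proved a power-law lower bound at low temperatures. Van Engelenburg and
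Lis~\cite{vEL} showed that on $\ZZ^2$ the decay is exponential for $\beta<\beta_c$, while
$\langle\sigma_a\bar\sigma_b\rangle\ge1/(8|a-b|)$ for $\beta\ge\beta_c$. Their argument extends
to lattices with reflection and rotation symmetries. A related proof of the transition is due to
Aizenman, Harel, Peled and Shapiro~\cite{AHPS}. Jumps at the transition, without the sharp
constant, were obtained by Chayes~\cite{Cha} for the stiffness and by Lammers~\cite{Lam1,Lam2}
for the dual height function. Park and Wu~\cite{PW} found precise asymptotics for the Villain
model at low temperatures.

The strongest results that we know of are in recent preprints of OpenAI~\cite{O1,O2,O3}. For the
nearest-neighbour model on $\ZZ^2$, it is shown in~\cite{O1} that the exponent exists for all
$\beta\ge\beta_c$, is at most $1/4$, and equals $1/4$ at $\beta_c$. The logarithmic correction
at $\beta_c$ is obtained in~\cite{O3}. The Gaussian limit on which~\cite{O1} rests is proved by
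reflecting in the axes and diagonals of $\ZZ^2$. Our main purpose is to establish the exponent,
and the bound $1/4$, on all periodic planar graphs.

For $p\in\RR^2$, let $Z_N(p)$ be the partition function of the spins in $NT$ (discretised as in
Section~\ref{sec:stiff}) with boundary condition $\theta_v=p\cdot v$. The \emph{stiffness
matrix} $\rho=\rho(\beta)$ and the \emph{spin stiffness} $\varrho=\varrho(\beta)$ are given by
\begin{equation}\label{eq:rho}
 p\cdot\rho p=-\lim_{N\to\infty}\frac1{|NT|}\,\frac{d^2}{dt^2}\Big|_{t=0}\log Z_N(tp),
 \qquad \varrho=\sqrt{\det\rho}.
\end{equation}
The limit exists by Proposition~\ref{P:stiff}. Let $\kappa$ be the square root of the determinant
of the quadratic form $p\mapsto|T|^{-1}\sum J_{vv'}(p\cdot(v-v'))^2$, where the sum is over edges
modulo translations. Linear maps of the plane change neither $\varrho$ nor $\kappa$. On $\ZZ^2$
with unit couplings, $\kappa=1$.

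\begin{theorem}[Universal bound on the exponent]\label{T:main}
For all $\Gamma$ and $J$ as above, there exists $\beta_c\in(0,\infty)$ with the following
properties.
\begin{enumerate}[(i)]
\item If $\beta<\beta_c$, then $\varrho(\beta)=0$ and
$\langle\sigma_a\bar\sigma_b\rangle_{\Gamma,\beta}$ decays exponentially in $|a-b|$.
\item If $\beta\ge\beta_c$, then $\varrho(\beta)\ge2/\pi$ and, as $|a-b|\to\infty$,
\[
 \langle\sigma_a\bar\sigma_b\rangle_{\Gamma,\beta}=|a-b|^{-\eta(\beta)+o(1)},
 \qquad\text{where}\quad \eta(\beta)=\frac1{2\pi\varrho(\beta)}\le\frac14 .
\]
\item On $[\beta_c,\infty)$, the function $\eta(\beta)-1/(2\pi\kappa\beta)$ is nonincreasing, and
$\eta(k\beta)\le\eta(\beta)/k$ for all integers $k\ge1$. In particular,
\[
 \eta(\beta)\le\min\Big\{\frac14-\frac1{2\pi\kappa}\Big(\frac1{\beta_c}-\frac1\beta\Big),\
 \frac1{4\lfloor\beta/\beta_c\rfloor}\Big\}.
\]
\end{enumerate}
\end{theorem}

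On $\ZZ^2$ with unit couplings, the conclusions of $(i)$ and $(ii)$ are due to~\cite{vEL,O1}.
The strict monotonicity in $(iii)$, which gives $\eta(\beta)<1/4$ for every $\beta>\beta_c$,
appears to be new in that case too. By~\cite{O1}, no smaller constant than $1/4$ works for all
graphs. One expects $\eta(\beta_c)=1/4$ on each of them, but we prove only the inequality
$\eta(\beta_c)\le1/4$.

We do not use any result of~\cite{O1,O2,O3}, but several ideas below appear there first. These
are the approximation of Bessel weights by Gaussian chains, the subadditive construction of the
stiffness and the resulting upper bound, the study of test functions that saturate this bound,
the summation over vortex positions that produces $2/\pi$, and the use of masses and pins for
the lower bound. In place of reflections we use the contraction property of Dirichlet forms,
applied to plane waves. This is combined with a mixing inequality that compares parallel and
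perpendicular boundary spins.

The proof is divided as follows.
\begin{itemize}
\item Section~\ref{sec:ineq} collects consequences of the inequality of Regev and
Stephens-Davidowitz~\cite{RSD}, which was brought to this subject in~\cite{AHPS}.
\item Section~\ref{sec:stiff} constructs the stiffness and bounds the two-point function from
above.
\item Section~\ref{sec:jump} shows that $\varrho$ cannot lie in $(0,2/\pi)$.
\item Section~\ref{sec:mix} recalls a percolation representation of the spins and proves the
mixing inequality.
\item Section~\ref{sec:gff} shows that the height function, with or without a mass, converges to
a Gaussian free field when $\varrho>0$.
\item Section~\ref{sec:annulus} estimates the cost of sending one unit of current across an
annulus.
\item Section~\ref{sec:end} glues annuli together, proves a differential inequality in $\beta$,
and concludes.
\end{itemize}
Constants $c,C\in(0,\infty)$ may depend on $\Gamma$, $J$ and $\beta$, and never on the scale $N$.

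\section{Currents and Gaussian inequalities}\label{sec:ineq}

Orient the edges and put $b_e=\beta J_e$. A \emph{current} is an integer-valued function $n$ on a
finite set of edges. Its weight is $w(n)=\prod_eI_{n_e}(b_e)$, where $I_k$ is the modified Bessel
function, and its divergence is $\delta n$. For a real function $A$ on edges we write
$(n,A)=\sum_en_eA_e$ and $|A|^2=\sum_eA_e^2$.

Let $S$ be a set of vertices of $G$, and let $\phi$ be a real function on the vertices. Write
$Z_G^{S,\phi}$ for the partition function with $\theta=\phi$ on $S$. The expansion
$e^{b\cos\theta}=\sum_kI_k(b)e^{ik\theta}$ gives
\begin{equation}\label{eq:fourier}
 Z_G^{S,\phi}=\sum_{\delta n=0\text{ off }S}w(n)e^{i(n,d\phi)},\qquad
 \langle\sigma_a\bar\sigma_b\rangle_{G,\beta}
 =\frac{\sum_{\delta n=\delta_a-\delta_b}w(n)}{\sum_{\delta n=0}w(n)}.
\end{equation}
Let $\PP_G^S$ be the probability measure proportional to $w$ on $\{\delta n=0\text{ off }S\}$,
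and let $\PP_G=\PP_G^\emptyset$.

\begin{definition}[Current models]
A \emph{current model} consists of a current $n$ and possibly finitely many other integer
variables, with weight
\[
 w(n)\,e^{Y_0}\prod_{j=1}^me^{-\lambda_j(Y_j-y_j)^2}.
\]
Here the $Y_j$ are real linear functions of the variables, $y_j\in\RR$ and
$\lambda_j\in[0,\infty]$. The last $m$ factors are called \emph{penalties}, or \emph{constraints}
if $\lambda_j=\infty$. We require the total mass $Z$ to be positive and finite. The
\emph{centred} model, marked by a superscript $0$, is obtained by setting $Y_0=0$ and all $y_j=0$.
\end{definition}

\begin{lemma}\label{L:RSD}
In a current model, the following hold for all linear functions $Y,Y'$.
\begin{enumerate}[(a)]
\item $\Var Y\ge\Var^0Y$.
\item The ratio $Z/Z^0$ is nonincreasing in each $\lambda_j$.
\item The function $F(Y)=\E^0[e^{iY}]$ is nondecreasing in each $\lambda_j$, and
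\[
 F(Y)\ge e^{-\frac12\Var^0Y},\qquad F(Y)^2F(Y')^2\le F(Y+Y')F(Y-Y').
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $w$ is a centred Gaussian weight and that all $\lambda_j$ are finite. The
centred model is then a Gaussian measure on a lattice $\mathcal L$. After completing the square,
the general model is the same Gaussian on a coset $\mathcal L+x$. Let $g(x)$ be the ratio of the
Gaussian masses of $\mathcal L+x$ and $\mathcal L$. The main theorem of~\cite{RSD} states that
\[
 g(x)^2g(y)^2\le g(x+y)g(x-y).
\]
Expanding to second order in $y$ gives $\nabla^2\log g(x)\ge\nabla^2\log g(0)$, which is $(a)$.
Then $(b)$ follows from
$\partial_{\lambda_j}\log(Z/Z^0)=\E^0[Y_j^2]-\E[(Y_j-y_j)^2]\le0$. By Poisson summation, $F$ is
the function $g$ of the dual lattice with the inverse quadratic form. Hence $(b)$ and the two
inequalities for $g$ give $(c)$.

To recover Bessel weights, write $n_e$ as a sum of $k$ integer variables with weights
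$j\mapsto(b_e/2k)^{j^2}$, as in~\cite{O1}. As $k\to\infty$, the law of this sum tends to
$e^{-b_e}I_{\cdot}(b_e)$, with convergence of all exponential moments. The inequalities pass to
this limit, and then to the limits $\lambda_j\to\infty$.
\end{proof}

We will use the following consequence constantly, under the name \emph{monotonicity}. Adding
penalties or constraints to a centred model decreases $\E[e^Y]$ and $\Var Y$, and increases
$F(Y)$. By Gaussian averaging of $F$, it also increases $\E[e^{-Q}]$ for each nonnegative
quadratic form $Q$, and hence the probability of any system of homogeneous linear constraints.

Applying $(a)$ to exponential tilts, and comparing with independent edges, we also get in every
centred model
\begin{equation}\label{eq:bare}
 \Var Y\le2\log\E[e^Y],\qquad \log\E[e^{(n,A)}]\le\sum_eb_e(\cosh A_e-1),\qquad
 \Var(n,A)\le\sum_eb_eA_e^2 .
\end{equation}
So $(n,A)$ has bounded exponential moments when $|A|$ is bounded. Perturbations with $|A|\to0$
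affect none of the limits below.

\section{The stiffness and the upper bound}\label{sec:stiff}

A \emph{domain} is the interior $D$ of a simple polygon. Choose a simple cycle of the dual graph
$\Gamma^\dagger$ that follows $N\partial D$ within bounded distance, and let $D_N$ be the part of
$\Gamma^\dagger$ on or inside it. Let $\PP_{D,N}$ be the centred model on the edges crossing
$D_N$, with the constraint $\delta n=0$ at all vertices enclosed by the cycle. Its currents are
exactly the gradients of integer-valued \emph{height functions} $h$ on the faces in $D_N$,
defined up to a constant. The choice of cycle will not matter. By periodicity, all limits are
therefore uniform over translations of $ND$.

For a bounded piecewise continuous vector field $A$ on the plane, put
\[
 X_N(A)=\sum_en_e\int_{e/N}A .
\]

\begin{proposition}\label{P:stiff}
There is a positive semidefinite matrix $\rho$ with the following properties.
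\begin{enumerate}[(i)]
\item For each domain $D$ and constant field $p$, we have
$\Var_{D,N}X_N(p)\to|D|\,p\cdot\rho p$.
\item Let $W$ be a bounded open set with piecewise smooth boundary, and let $A$ vanish outside
$W$. Consider any centred models in which $\delta n=0$ at all vertices of $NW$, except possibly
within bounded distance of its boundary. Then
\[
 \limsup_{N\to\infty}\log\E[e^{X_N(A)}]\le\frac12\int A\cdot\rho A .
\]
\end{enumerate}
\end{proposition}

By~\eqref{eq:fourier}, this is the matrix in~\eqref{eq:rho}.

\begin{proof}
Let $q_m(p)=|T|^{-1}\Var_{T,m}X_m(p)$. Fix $m$, and cover all but a fraction $O(1/m)$ of $NW$ by
disjoint lattice translates of $T_m$. Drop all constraints except those inside these tiles. This
increases $\E[e^{X_N(A)}]$, and it makes the tiles and the remaining edges independent. Each of
them contributes a centred term of order $1/N$. A Taylor expansion gives
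\[
 \limsup_N\log\E[e^{X_N(A)}]\le\frac12\int q_m(A)+O(1/m).
\]
Taking $W=T$ and $A=p1_T$, and using~\eqref{eq:bare}, we get
$\limsup_Nq_N(p)\le q_m(p)+O(1/m)$. Thus $q_m$ converges to a quadratic form $\rho$, and $(ii)$
follows. So does the upper bound in $(i)$.

For the lower bound, place $D$ inside a large multiple $T'$ of $T$ and drop the constraints along
$N\partial D$. This increases the variance and makes the two sides independent. Applying $(ii)$
to the outside gives
$|T'|\,p\cdot\rho p\le\liminf_N\Var_{D,N}X_N(p)+|T'\setminus D|\,p\cdot\rho p$.
\end{proof}

The next statement is the bound of~\cite{MS} with the bare coupling replaced by the stiffness.

\begin{corollary}\label{C:upper}
If $\varrho'>\varrho$, then
$\langle\sigma_a\bar\sigma_b\rangle_{\Gamma,\beta}\le|a-b|^{-1/(2\pi\varrho')+o(1)}$.
\end{corollary}

\begin{proof}
After a linear change of coordinates, $\rho\le\varrho'I$. Fix a large $L$. Consider the model in
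which $\delta n=0$ is imposed only at the vertices whose distance from $a$ is in $[N/2,2LN]$. The
flux out of this annulus is the integer $\Phi=X_N(\nabla\phi)$, where $\phi$ is
$\log|z|/\log L$ truncated to $[0,1]$, with the origin at $a$. Since
$\int|\nabla\phi|^2=2\pi/\log L$, Proposition~\ref{P:stiff} and the Chernoff bound give
$\PP(\Phi\ge1)\le2L^{-1/(4\pi\varrho')}$ for large $N$. By symmetry,
\[
 \PP(\Phi=1)/\PP(\Phi=0)\le4L^{-1/(4\pi\varrho')}.
\]
Take these annuli around both $a$ and $b$, for all large $N=(8L)^j$ with $8LN<|a-b|$. In the
second formula of~\eqref{eq:fourier}, each flux is $\pm1$ in the numerator and $0$ in the
denominator. Keep these constraints and those inside the annuli, and drop the others. By
Lemma~\ref{L:RSD}$(b)$, the two-point function is at most the product of the above ratios. There
are $2\log|a-b|/\log(8L)-O(1)$ of them, and $L$ is arbitrarily large.
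\end{proof}

\section{Positive stiffness implies stiffness at least $2/\pi$}\label{sec:jump}

From now until Proposition~\ref{P:lower} we assume that $\varrho>0$, and we use coordinates in
which $\rho=\varrho I$.

Give each face $u\in D_N$ the weight $a_u=\operatorname{area}(u)/N^2$ and a position in $D$
within $O(1/N)$ of $u/N$. A piecewise continuous function $f$ on $D$ is then a function on $D_N$.
Write
\[
 h(f)=\sum_ua_uh_uf_u,\qquad \|f\|^2=\sum_ua_uf_u^2,\qquad \bar h=h(1)\Big/\sum_ua_u .
\]
We use $\|\cdot\|$ and $(\cdot,\cdot)$ for this norm and inner product, and for their limits in
$L^2(D)$. By the discrete Poincar\'e inequality and duality,
\begin{equation}\label{eq:poincare}
 (h-\bar h)(f)=(n,A)\quad\text{for some $A$ with }|A|\le C_D\|f\|.
\end{equation}

By~\eqref{eq:bare} and~\eqref{eq:poincare}, every sequence of scales has a subsequence along
which the variables $(h-\bar h)(f)$ and $X_N(A)$ converge jointly under $\PP_{D,N}$, with their
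exponential moments. Call the limits $H(f)$ and $X(A)$. They are linear in their arguments, and
continuous in mean square with respect to the $L^2(D)$ norm.

Let $\cH=H^1(D)/\RR$ with norm $\|\nabla g\|$, and let $(\cH^*,\|\cdot\|_*)$ be its dual. We
identify $f\in L^2(D)$ with the functional $g\mapsto\int f(g-\bar g)$. We write $\curl A$ for the
functional $g\mapsto\int A\cdot\nabla^\perp g$, so that $\|f\|_*=\min\{\|A\|:\curl A=f\}$. For
$A\in C_c^\infty(D)$, the Stokes formula on each face gives
\[
 X(A)=H(\curl A).
\]
Such fields are dense, in the graph norm, among those with $\curl A\in L^2(D)$. Hence $X(A)$
depends only on $\curl A$, and the last formula extends $H$ to $\cH^*$.

\begin{lemma}\label{L:tilt}
Every subsequential limit satisfies
\begin{equation}\label{eq:domination}
 \Var H(f)\le2\log\E[e^{H(f)}]\le\varrho\|f\|_*^2,\qquad f\in\cH^*.
\end{equation}
Moreover, for each nonconstant affine function $\ell$, we can write
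$H(f)=H^\circ(f)+\xi f(\ell)$, where $\xi$ is a centred Gaussian variable of variance
$\varrho/\|\nabla\ell\|^2$ that is independent of $H^\circ$.
\end{lemma}

\begin{proof}
The first claim follows from~\eqref{eq:bare} and Proposition~\ref{P:stiff}$(ii)$. Let
$p=\nabla^\perp\ell$, and let $A$ be orthogonal to $p$ in $L^2(D)$. The function
\[
 t\mapsto\log\E[e^{X(A)+tX(p)}]-\tfrac12\varrho t^2\|p\|^2
\]
is convex by Lemma~\ref{L:RSD}$(a)$ and Proposition~\ref{P:stiff}$(i)$. It is bounded above by
$\frac12\varrho\|A\|^2$, and is therefore constant. So $X(p)$ is Gaussian and independent of the
family of all such $X(A)$. Take $\xi=X(p)/\|p\|^2$.
\end{proof}

Next we show that the mean height, which is well defined modulo one, equidistributes.

\begin{lemma}\label{L:phase}
If $k\in\ZZ\setminus\{0\}$ and $\sup_N|A_N|<\infty$, then
$\E_{D,N}[e^{2\pi ik\bar h+i(n,A_N)}]\to0$.
\end{lemma}

\begin{proof}
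Apply Lemma~\ref{L:RSD}$(c)$ with $Y=2\pi k\bar h+(n,A_N)$ and $Y'=(n,A_N)$. Since $F(Y')$ is
bounded below, it suffices to treat $A_N=0$.

Let $R$ be a rectangle of bounded width and length $L+C$. Inside $R_N$ place two disjoint lattice
translates of $D_N$, at distance $LN+O(1)$ along the long side. Let $\bar h_1,\bar h_2$ be their
mean heights. Dropping the constraints outside the two copies gives
\[
 \E_{D,N}[e^{2\pi ik\bar h}]^2\le\E_{R,N}[e^{2\pi ik(\bar h_1-\bar h_2)}].
\]
By Lemma~\ref{L:tilt}, every subsequential limit of $\bar h_1-\bar h_2$ has an independent
Gaussian summand of variance $\varrho L^2/|R|\ge cL$. Now let $L\to\infty$.
\end{proof}

We can now compare the energy of a vortex with its entropy.

\begin{proposition}\label{P:jump}
If $\varrho>0$, then $\varrho\ge2/\pi$.
\end{proposition}

\begin{proof}
Mark an interior point of each face, periodically, and identify the face with this point. Let
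$\alpha_u=d\arg(\cdot-u)$, which we also regard as a function on edges by integration. Let
$Q_N(u)$ be the discretised square of side $N$ centred at $u$, again chosen periodically. Put
\[
 \zeta_N=\min_u\E_{Q_N(u)}[e^{i(n,\alpha_u)}]\in(0,1].
\]
Let $\chi$ be a smooth cutoff at scale $N$, supported in the square and equal to one near $u$. By
the Stokes formula, $(n,\chi\alpha_u)=2\pi h_u+h(f)$, where $f$ is bounded and has total weight
$-2\pi$. Together with~\eqref{eq:poincare}, this gives
\begin{equation}\label{eq:vortex}
 (n,\alpha_u)\equiv-2\pi\bar h+(n,A_N)\pmod{2\pi},\qquad |A_N|\le C .
\end{equation}

Fix a large integer $L$ and a face $u_0$. Let $u_1,\dots,u_m$ be faces containing the points
$u_0+2Nz$, where $z\in\ZZ^2$ and $0<|z|\le L/20$. Thus $m\ge cL^2$. For each $j$, choose a form
$\tilde\alpha_j$ that is closed away from $u_j$, equals $\alpha_{u_j}$ within distance $LN/5$ of
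$u_0$, equals $\alpha_{u_0}$ beyond distance $LN/4$, and is $O(1/LN)$ in between. It is obtained
by cutting off $\arg\frac{z-u_j}{z-u_0}$, which is single-valued in the transition region. For
currents on $Q_{LN}(u_0)$ we have
\[
 Y_j:=(n,\tilde\alpha_j-\alpha_{u_0})=2\pi(h_{u_j}-h_{u_0})\in2\pi\ZZ .
\]
We may therefore add integer variables $l_j$, with penalties $e^{-(Y_j-2\pi l_j)^2/2}$, without
changing the law of $n$.

Now drop the constraints along the boundaries of the squares $Q_N(u_j)$, $j\ge1$. Let $F'$ be the
characteristic function of the cut model without the new penalties. In that model the small
squares and the rest are all independent. Monotonicity and Poisson summation over the $l_j$ give
\[
 \E_{Q_{LN}(u_0)}[e^{i(n,\alpha_{u_0})}]\ge
 \frac{\sum_{k\in\ZZ^m}e^{-|k|^2/2}F'\big((n,\alpha_{u_0})+\sum_jk_jY_j\big)}
      {\sum_{k\in\ZZ^m}e^{-|k|^2/2}F'\big(\sum_jk_jY_j\big)} .
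\]
If $k_j\ne0$, the factor of $Q_N(u_j)$ in the denominator tends to zero, by~\eqref{eq:vortex} and
Lemma~\ref{L:phase}. So the denominator tends to one.

All terms of the numerator are positive, and we keep those in which $k$ is a standard basis
vector. In the $j$th such term, the square $Q_N(u_j)$ contributes at least $\zeta_N$. Outside this
square, $\int|\tilde\alpha_j|^2\le2\pi\log L+C$. By Lemma~\ref{L:RSD}$(c)$ and
Proposition~\ref{P:stiff}, the outside contributes at least $cL^{-\pi\varrho}$. Hence, with $c$
independent of $L$,
\[
 \zeta_{LN}\ge cL^{2-\pi\varrho}\zeta_N\qquad\text{for all }N\ge N_0(L).
\]
If $\pi\varrho<2$, iterating this with a large $L$ contradicts $\zeta_N\le1$.
\end{proof}

\section{Percolation representation and mixing}\label{sec:mix}

Write $\sigma_v=\sx_v+i\sy_v$. Given $|\sx|$, the signs of $\sx$ and of $\sy$ are independent
ferromagnetic Ising models. Let $\omega$ be the Fortuin--Kasteleyn configuration of the first one.
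We write $\bP_G^S$ for the joint law when $\theta=0$ on $S$, and $\bP_G=\bP_G^\emptyset$. Then
\begin{equation}\label{eq:ES}
 \langle\sigma_a\bar\sigma_b\rangle_{G,\beta}=2\langle\sx_a\sx_b\rangle_{G,\beta}
 =2\,\mathbf E_G\big[|\sx_a||\sx_b|\,1\{a\leftrightarrow b\text{ in }\omega\}\big].
\end{equation}

The following monotonicity is known, see~\cite{Cha,CC,DF}. We need it for a wider class of
models. The two components may have different nonnegative couplings and external fields, and each
single-spin measure may be any measure on the circle that is invariant under both sign changes.
Pinned spins are obtained as limits of infinite fields.

\begin{lemma}\label{L:FKG}
In this class, $(|\sx|,\omega)$ is positively associated. It is stochastically increasing in the
couplings and fields of $\sx$, and decreasing in those of $\sy$. Expectations of monomials in
$\sx$ are monotone in the same way.
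\end{lemma}

\begin{proof}
The density of $|\sx|$ with respect to a product measure is a product of two Ising partition
functions. By the Griffiths inequalities, the first is log-supermodular in $|\sx|$ and the second
in $|\sy|$. Since $|\sy_v|$ is a decreasing function of $|\sx_v|$, the FKG lattice condition holds.
By the same inequalities, the logarithmic derivative of the density in a parameter of $\sx$ is
increasing in $|\sx|$, and for a parameter of $\sy$ it is decreasing. This proves the claims for
$|\sx|$. Given $|\sx|$, the law of $\omega$ is positively associated. Both this law and the
conditional expectation of a monomial increase with $|\sx|$ and with the parameters of $\sx$.
\end{proof}

The two extreme boundary conditions for this order are $\theta=0$ and $\theta=\pi/2$. They differ
by a rotation, and this leads to a mixing estimate.

\begin{lemma}\label{L:mix}
Let $K$ and $S$ be disjoint sets of vertices of $G$. Put $\Phi=\sum_{v\in K}\delta n_v$ and
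$\eps=\frac{\pi^2}8\Var\Phi$, where the variance is under $\PP_G^{K\cup S}$. Suppose that the
event $\mathcal A$ depends only on $\omega$ on the edges inside $K$, and that $A$ is supported on
these edges. Then
\[
 \bP_G^S(\mathcal A)\le e^\eps\,\bP_G(\mathcal A),\qquad
 \E_G[e^{-(n,A)^2}]\le e^\eps\,\E_G^S[e^{-(n,A)^2}].
\]
\end{lemma}

\begin{proof}
Let $\chi$ be the density of $\theta|_S$ at $0$, relative to the uniform measure. Since
\[
 \chi=\lim_{t\to\infty}I_0(t)^{-|S|}\Big\langle\exp\Big(t\sum_{v\in S}\sx_v\Big)\Big\rangle,
\]
it is monotone as in Lemma~\ref{L:FKG}. Let $\chi_+$ and $\chi_-$ be its values when the spins of
$K$ are pinned at the angles $0$ and $\pi/2$ respectively. Then $\chi\in[\chi_-,\chi_+]$. The same
bounds hold for the value $\chi'$ obtained after deleting the edges inside $K$.

They also hold for the value $\chi''$ obtained after conditioning on $|\sx|$ in $K$ and on
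$\omega$ inside $K$. Indeed, this conditioning leaves two Ising signs at each vertex of $K$, with
$\sx$-couplings equal to $0$ or $\infty$ inside $K$. From there, pinning $K$ at the angle $0$
amounts to raising parameters of $\sx$ and lowering parameters of $\sy$. Pinning at $\pi/2$ does
the opposite.

By rotation invariance,~\eqref{eq:fourier} and Lemma~\ref{L:RSD}$(c)$,
\[
 \chi_-/\chi_+=\E_G^{K\cup S}[e^{i\pi\Phi/2}]\ge e^{-\eps}.
\]
The density of $\bP_G^S$ with respect to $\bP_G$ on the data in $K$ is $\chi''/\chi$, and this
proves the first inequality.

For the second, note that $1/\chi=\PP_G^S(\delta n=0\text{ on }S)$. The ratio of the two
expectations in the statement is the factor by which the penalty $e^{-(n,A)^2}$ changes this
probability. By monotonicity, imposing $n=0$ inside $K$ increases the probability further, to
$1/\chi'$. The ratio is thus at most $\chi/\chi'\le e^\eps$.
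\end{proof}

\begin{corollary}\label{C:local}
Let $|A|\le1$, with $A$ supported within distance $r\ge1$ of a point $z$, and let $G$ contain the
ball of radius $2R$ around $z$. In any centred model with $\delta n=0$ within distance $R$ of $z$,
\[
 \Var(n,A)\le\Var_G(n,A)+C(r/R)^c .
\]
\end{corollary}

\begin{proof}
We may assume that $R/r$ is large. Let $K$ be the set of vertices within distance $r$ of $z$, and
$S$ the set of vertices of $G$ beyond distance $R$. By monotonicity, the left-hand side is at most
$\Var_G^S(n,A)$. Using a truncated logarithm in~\eqref{eq:bare}, we find
$\E[e^{t|\Phi|}]\le2e^{t/2}$ for $t=c\log(R/r)$. As $\Phi$ is an integer,
$\Phi^2\le Ce^{t(|\Phi|-1)}$, and so $\eps\le C(r/R)^c$. Apply Lemma~\ref{L:mix} to $\sqrt sA$ and
expand in $s\in(0,1]$. Fourth moments are bounded, so
$\Var_G^S(n,A)\le\Var_G(n,A)+Cs+C\eps/s$. Take $s=\sqrt\eps$.
\end{proof}

\section{Positive stiffness implies a Gaussian limit}\label{sec:gff}

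Here $D$ is a domain made of finitely many squares of a grid, and constants may depend on $D$.
For $M>0$, let $\mu$ be the \emph{massive} height function, that is, the law on $\ZZ^{D_N}$ with
weight
\[
 w(\nabla h)\exp\big(-\tfrac12M^2\|h\|^2\big).
\]

\begin{proposition}\label{P:GFF}
Let $\Delta$ be the Neumann Laplacian of $D$. As $N\to\infty$,
\[
 \log\E_{D,N}[e^{X_N(A)}]\to\tfrac12\varrho\|\curl A\|_*^2,\qquad
 \log\mu(e^{h(f)})\to\tfrac12\big(f,(M^2-\varrho^{-1}\Delta)^{-1}f\big).
\]
\end{proposition}

The quantity $\|h\|^2$ is not tight, so we first show that its short wavelengths act as a
constant. Let $\Pi_0h=\bar h$. For $j\ge1$, let $\Pi_j$ be the orthogonal projection that
averages over the squares of the grid after $j-1$ dyadic refinements. Once the mesh is below a
large constant times $1/N$, we let $\Pi_j$ be the identity. Define $\mu_j$ like $\mu$, with
$\|\Pi_jh\|^2$ in place of $\|h\|^2$.

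\begin{lemma}\label{L:wick}
For fixed $M$ and $f$, and any function $\Psi$ of at most exponential growth,
\[
 \lim_{j\to\infty}\limsup_{N\to\infty}\big|\mu(\Psi(h(f)))-\mu_j(\Psi(h(f)))\big|=0 .
\]
\end{lemma}

\begin{proof}
We work under $\PP_{D,N}$. Let $Q_j=\|\Pi_{j+1}h-\Pi_jh\|^2$. Expand in a Haar basis and
apply~\eqref{eq:poincare} locally. This writes $Q_j$ as a sum of $O(4^j)$ terms $4^{-j}(n,A)^2$,
with a bounded number of terms for each square of level $j$. In each term, $|A|\le C$ and $A$ is
supported within distance $C2^{-j}N$ of its square.

Lay down a coarser grid of mesh $2^{-j/2}N$, and retain those of its boxes whose vertices are all
enclosed by $D_N$. Keep only the terms that lie in a retained box $G$, at distance at least
$C2^{-3j/4}N$ from its boundary, and let $Q_G$ be their sum in $G$. The discarded terms are
nonnegative, and their total mean is $O(2^{-j/4})$. By Corollary~\ref{C:local}
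and~\eqref{eq:bare},
\[
 \sum_G\E_G[Q_G]\ge\E[Q_j]-C2^{-cj},\qquad \sum_G\E_G[Q_G^2]\le C2^{-j}.
\]
Impose $n=0$ on all edges that are not inside a retained box. By monotonicity, for $\lambda\ge0$,
\[
 \E[e^{-\lambda Q_j}]\le\prod_G\E_G[e^{-\lambda Q_G}]
 \le\exp\big(-\lambda\E[Q_j]+C\lambda2^{-cj}+C\lambda^22^{-j}\big).
\]
The inequalities of Jensen and H\"older, the latter with exponents $2(j+1)^2$, now give for every
set $\mathcal I$ of levels
\begin{equation}\label{eq:nelson}
 0\le\log\E\Big[\exp\Big(-\lambda\sum_{j\in\mathcal I}(Q_j-\E[Q_j])\Big)\Big]
 \le C(\lambda+\lambda^2)\sum_{j\in\mathcal I}2^{-cj}.
\end{equation}

Let $W_{<j}$ and $W_{\ge j}$ be the exponential in~\eqref{eq:nelson} with $\lambda=M^2/2$, for the
levels below $j$ and for the remaining levels respectively. Uniformly in $N$, the variable
$W_{<j}$ has mean at least one and is bounded in every $L^p$, while $W_{\ge j}\to1$ in $L^2$. The
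law $\mu$ is obtained from $\PP_{D,N}$ by weighting with $W_{<j}W_{\ge j}$, and summing over the
additive integer constant with weight $e^{-M^2\|\bar h\|^2/2}$. This last sum is bounded above and
below. The law $\mu_j$ is obtained in the same way without $W_{\ge j}$. The claim follows from
H\"older's inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:GFF}]
Pass to a subsequential limit $H$. We will show that equality holds in~\eqref{eq:domination}.
Consider the quadratic form
\[
 \cE(\phi)=M^2\|\phi\|^2-M^4\Var_\mu h(\phi),
\]
and write $\cE(\cdot,\cdot)$ for the associated bilinear form.

\emph{Step 1: a lower bound on $\cE$.} Let $f$ have mean zero on $D_N$, and let $g$ be arbitrary.
By Lemma~\ref{L:RSD}$(b)$, the ratio
\[
 \sum_hw(\nabla h)e^{th(f)-s\|h-tg\|^2/2}\Big/\sum_hw(\nabla h)e^{-s\|h\|^2/2}
\]
is nonincreasing in $s$. It tends to $\E_{D,N}[e^{th(f)}]$ as $s\downarrow0$. Comparing with
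$s=M^2$, to second order in $t$, gives $\Var_\mu h(f+M^2g)\le\Var_{D,N}h(f)+M^2\|g\|^2$. With
$g=\phi-f/M^2$, this reads
\begin{equation}\label{eq:Elower}
 \cE(\phi)\ge2(f,\phi)-\Var_{D,N}h(f)-M^{-2}\|f\|^2 .
\end{equation}
In particular $0\le\cE(\phi)\le M^2\|\phi\|^2$.

\emph{Step 2: affine functions.} By Lemma~\ref{L:phase}, $\bar h$ modulo one is asymptotically
uniform and independent of $H$. So under $\mu_j$, the field $h$ converges to $\gamma+H$. Here the
law of $H$ is weighted by $e^{-M^2\|\Pi_jH\|^2/2}$, and $\gamma$ is an independent Gaussian
constant of variance $1/(M^2|D|)$. By Lemma~\ref{L:wick}, $\cE(1)\to0$.

Let $\ell\ne0$ be affine with mean zero, and use the decomposition of Lemma~\ref{L:tilt}. Given
$H^\circ$, the weighted law of $\xi$ is Gaussian with inverse variance
$\|\nabla\ell\|^2/\varrho+M^2\|\Pi_j\ell\|^2$. By Lemma~\ref{L:wick} again,
\[
 \liminf_NM^4\Var_\mu h(\ell)\ge\frac{M^4\|\ell\|^4}{M^2\|\ell\|^2+\|\nabla\ell\|^2/\varrho}
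 \ge M^2\|\ell\|^2-\frac{\|\nabla\ell\|^2}\varrho .
\]
In other words, $\limsup_N\cE(\ell)\le\|\nabla\ell\|^2/\varrho$.

\emph{Step 3: plane waves.} The sequence $k\mapsto I_k(b)$ is log-concave, so $\mu$ satisfies the
FKG inequality. Hence $c_{uu'}=M^4a_ua_{u'}\mu(h_uh_{u'})\ge0$. We have the identity
\[
 \cE(\phi)=\cE(1,\phi^2)+\tfrac12\sum_{u,u'}c_{uu'}(\phi_u-\phi_{u'})^2 .
\]
For bounded $\phi$, the first term tends to zero, by Step~2 and the Cauchy--Schwarz inequality.
Put $\phi_1=\cos\ell$ and $\phi_2=\sin\ell$. Since $|e^{is}-e^{it}|\le|s-t|$,
\[
 \limsup_N\big(\cE(\phi_1)+\cE(\phi_2)\big)\le\limsup_N\cE(\ell)
 \le\frac{\|\nabla\ell\|^2}\varrho=\frac{\|\nabla\phi_1\|^2+\|\nabla\phi_2\|^2}\varrho .
\]
Insert~\eqref{eq:Elower}, let $N\to\infty$, and then let $M\to\infty$. By density, for all
$f_1,f_2\in\cH^*$,
\[
 \sum_{i=1,2}\big(2f_i(\phi_i)-\Var H(f_i)\big)\le\varrho^{-1}\sum_{i=1,2}\|\nabla\phi_i\|^2 .
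\]
For $f_i=\varrho^{-1}(\nabla\phi_i,\nabla\,\cdot\,)$, this says that
$\sum_i\Var H(f_i)\ge\varrho\sum_i\|f_i\|_*^2$. The nonnegative quadratic form
$\varrho\|f\|_*^2-\Var H(f)$ therefore vanishes at $f_1$ and $f_2$. It then vanishes on the closed
span of all such functionals. This span is $\cH^*$, because plane waves span a dense subspace
of $\cH$.

Thus~\eqref{eq:domination} is an equality for every subsequential limit, which proves the first
claim. It follows that $\mu_j$ has a Gaussian limit with covariance
$(M^2\Pi_j-\varrho^{-1}\Delta)^{-1}$. Letting $j\to\infty$ and using Lemma~\ref{L:wick} proves the
second claim.
\end{proof}

\section{One unit of current across an annulus}\label{sec:annulus}

Fix a large integer $L$, and let $G$ contain the box $[-2LN,2LN]^2$. Let $S$ consist of the
vertices with $|v|_\infty\le2N$ or $|v|_\infty\ge(L-1)N$. Let $\Phi$ be the flux from the inner
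part of $S$ to the outer part.

\begin{proposition}\label{P:annulus}
There is $c>0$, independent of $L$, such that
\[
 \liminf_{N\to\infty}\frac{\PP_G^S(\Phi=1)}{\PP_G^S(\Phi=0)}\ge cL^{-1/(4\pi\varrho)}.
\]
\end{proposition}

We cut the annulus open, and pin the height to $0$ on one side of the cut and to $1$ on the other.
Let
\[
 D=\{1<|z|_\infty<L\}\setminus\{z_1>0,\ |z_2|\le\tfrac14\},\qquad
 P_0=[1,L]\times[\tfrac14,\tfrac12],\qquad R_0=[1,L]\times[\tfrac14,\tfrac34],
\]
and let $P_1,R_1$ be the corresponding rectangles below the cut. Pinning is an event of very small
probability, so Proposition~\ref{P:GFF} does not apply to it directly. The next lemma shows that a
large mass makes its cost almost independent of what happens elsewhere.

Cover each $P_i$ by $O(M^2)$ squares $B\subset P_i$ of side $\delta/M$, where $\delta$ is a small
constant to be fixed. Write $h_B$ for the weighted average of $h$ over $B$. We need the following
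standard form of the Poincar\'e inequality. If $g$ vanishes on a connected subset of $D_N$ that
meets $B$ and leaves $3B$, then $g_B^2\le C\sum_e(\nabla_eg)^2$. It follows by summing along
horizontal or vertical lines, since one of the two projections of such a set is at least as long
as the side of $B$. By duality and~\eqref{eq:bare}, in any centred model where $h$ vanishes on
such a set,
\begin{equation}\label{eq:C0}
 \Var h_B\le C_0 .
\end{equation}
Here $C_0$ does not depend on $\delta$ or $M$, provided that $N$ is large.

\begin{lemma}\label{L:pin}
Let $i\in\{0,1\}$, and let $\phi\ge0$ vanish on $R_i$. Let $\nu$ be the law with weight
$w(\nabla h)e^{-M^2\|h-\phi\|^2/2}$, conditioned on $h=1$ on a possibly empty set $\Sigma$ of
faces outside $R_i$. Let $\nu^0$ be the centred model. If $\Var_{\nu^0}h_B\ge C_0+1$ for all
squares $B\subset P_i$, then
\[
 \frac{\nu(h=0\text{ on }P_i)}{\nu^0(h=0\text{ on }P_i)}
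 \ge1-\sum_{B\subset P_i}\nu(h_B)^{2/3}\,\nu(h_B^4)^{1/3}.
\]
\end{lemma}

\begin{proof}
Extend $h$ to the cable graph, as in~\cite{Lupu,vEL,Lam1}. This means that along the dual of $e$
we run a continuous-time simple random walk bridge of duration $b_e$. Put $\psi_u=M^2a_u\phi_u$.
Given $h$, mark the faces independently with probabilities $1-e^{-2\psi_u\max(h_u,0)}$. Let $\cG$
be the union of the components of $\{h\ge1\}$ that contain a marked face or a face of $\Sigma$.
Let $\cF$ be generated by the marks, by $\cG$, and by $h$ on $\cG$.

The walks have unit steps, so the exploration of $\cG$ stops at points where $h=0$. By the strong
Markov property, given $\cF$, the function $h1_{\cG^c}$ has the law $\nu^0$ conditioned to vanish
on the closure of $\cG$, and weighted by $\prod_ue^{-\psi_u|h_u|}$. Each factor $e^{-\psi|h|}$ is
a mixture of centred Gaussian weights. Subdividing the edges at the boundary points of $\cG$, we
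see that this conditional law is a mixture of centred models, each obtained from $\nu^0$ by adding
penalties and constraints. By monotonicity,
\begin{equation}\label{eq:avoid}
 \nu(h=0\text{ on }P_i)\ge\nu(\cG\text{ contains no face of }P_i)\,\nu^0(h=0\text{ on }P_i).
\end{equation}

Fix $B$, and let $q$ be the probability that $\cG$ contains a face of $B$. Put
$V^0=\Var_{\nu^0}h_B$ and $Y=\nu(h_B\mid\cF)=(h1_{\cG})_B\ge0$. By monotonicity, we always have
$\Var(h_B\mid\cF)\le V^0$. Every component of $\cG$ leaves $R_i$. So if $\cG$ meets $B$,
then~\eqref{eq:C0} gives $\Var(h_B\mid\cF)\le C_0\le V^0-1$. On the other hand,
Lemma~\ref{L:RSD}$(a)$ bounds the total variance from below. Altogether,
\[
 V^0\le\Var_\nu h_B\le\nu(Y^2)+V^0-q .
\]
By the inequalities of H\"older and Jensen, $q\le\nu(Y^2)\le\nu(h_B)^{2/3}\nu(h_B^4)^{1/3}$. Sum
over $B$ and use~\eqref{eq:avoid}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:annulus}]
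Let $\mu_\phi$ be the massive law on $D_N$ with $\|h-\phi\|^2$ in place of $\|h\|^2$. A prime will
denote conditioning on $h=0$ on $P_0$. In polar coordinates $(r,\vartheta)$, with
$\vartheta\in(0,2\pi)$, let $\phi_*$ be $(\vartheta-2/r)/(2\pi-4/r)$ truncated to $[0,1]$. Then
$\phi_*=i$ on $R_i$, and
\begin{equation}\label{eq:energy}
 \|\nabla\phi_*\|^2\le\frac{\log L}{2\pi}+C
\end{equation}
with an absolute constant $C$.

Add the following constraints to $\PP_G^S$: the current is a gradient on $D_N$, it vanishes on all
other edges, and its height is constant on each $P_i$. The flux is then the difference of these
two constants. Normalise $h=0$ on $P_0$, and add the penalty $e^{-M^2\|h-\phi_*\|^2/2}$. By
Lemma~\ref{L:RSD}$(b)$,
\begin{equation}\label{eq:three}
 \frac{\PP_G^S(\Phi=1)}{\PP_G^S(\Phi=0)}\ge
 e^{-M^2\|\phi_*\|^2/2}\mu\big(e^{M^2h(\phi_*)}\big)\cdot
 \frac{\mu_{\phi_*}(h=0\text{ on }P_0)}{\mu(h=0\text{ on }P_0)}\cdot
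 \frac{\mu'_{\phi_*}(h=1\text{ on }P_1)}{\mu'(h=0\text{ on }P_1)} .
\end{equation}
Write $\mathcal R=M^2(M^2-\varrho^{-1}\Delta)^{-1}$. By Proposition~\ref{P:GFF}, the spectral
theorem and~\eqref{eq:energy}, the first factor tends to
\[
 \exp\big(-\tfrac12M^2(\phi_*,(1-\mathcal R)\phi_*)\big)
 \ge\exp\big(-\|\nabla\phi_*\|^2/2\varrho\big)\ge cL^{-1/(4\pi\varrho)}.
\]
It remains to show that the other two factors are at least $1-\eps$. Here and below, $\eps$ stands
for any quantity whose upper limit as $N\to\infty$ is at most $Ce^{-cM}$. From now on constants
may depend on $L$ and $\delta$, but not on $M$.

By Proposition~\ref{P:GFF}, under $\mu_\phi$ the variable $h_B$ has a Gaussian limit. Its mean is
$(\mathcal R\phi)_B$, and its variance $V_B$ does not depend on $\phi$. Rescaling by $M$ shows that
$V_B$ is of order $\log(1/\delta)$, uniformly in $B$ and in large $M$. We fix $\delta$ so that
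$C_0+3\le V_B\le C$. The resolvent decays exponentially: for sets $W,W'$ at distance at least
$1/4$, the operator norm of $1_W\mathcal R1_{W'}$ is at most $Ce^{-cM}$.

\emph{The first pin.} Let $0\le\phi\le1$ vanish on $R_0$. For $B\subset P_0$, we have
$\mu_\phi(h_B)\le\eps$ and $\mu_\phi(h_B^4)\le C$. Lemma~\ref{L:pin} with $\Sigma=\emptyset$ gives
\begin{equation}\label{eq:first}
 \frac{\mu'(e^{M^2h(\phi)})}{\mu(e^{M^2h(\phi)})}
 =\frac{\mu_\phi(h=0\text{ on }P_0)}{\mu(h=0\text{ on }P_0)}\ge1-\eps .
\end{equation}
With $\phi=\phi_*$, this bounds the second factor in~\eqref{eq:three}.

\emph{The second pin.} Let $B\subset P_1$. Taking for $\phi$ a small multiple of $1_B$
in~\eqref{eq:first}, we get $\log\mu'(e^{sh_B})\ge\frac12s^2V_B-\eps$ for each small fixed $s>0$.
By monotonicity, $h_B$ has bounded exponential moments under $\mu'$, and so
$\log\mu'(e^{sh_B})\le\frac12s^2\Var_{\mu'}h_B+Cs^4$. Choosing $s$ small, and then $M$ and $N$
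large, yields $\Var_{\mu'}h_B\ge C_0+1$.

Next, for real $s$, use monotonicity in the numerator and~\eqref{eq:first} in the denominator to
get
\[
 \mu'_{\phi_*}(e^{sh_B})=\frac{\mu'(e^{M^2h(\phi_*)+sh_B})}{\mu'(e^{M^2h(\phi_*)})}
 \le(1+\eps)\,\mu_{\phi_*}(e^{sh_B}).
\]
Since $\mathcal R1=1$ and $1-\phi_*$ vanishes on $R_1$, it follows that
$\mu'_{\phi_*}(e^{s(1-h_B)})\le e^{\eps+Cs^2}$ for $|s|\le1$. Hence $1-h_B$ has a bounded fourth
moment under $\mu'_{\phi_*}$. By Jensen's inequality its mean is at most $\eps/s+Cs$ for
$s\in(0,1]$, which is exponentially small in $M$ for a suitable $s$.

We can now apply Lemma~\ref{L:pin} to the height function $1-h$, with $i=1$, $\phi=1-\phi_*$ and
$\Sigma=P_0$. Its centred model is $\mu'$. Thus the third factor in~\eqref{eq:three} is at least
$1-\eps$. Letting $M\to\infty$ finishes the proof.
\end{proof}

\section{Positive stiffness implies a power-law lower bound}\label{sec:end}

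\subsection{Gluing annuli}
We join crossings of consecutive annuli by circuits of $\omega$. In this subsection, $G$ is any
finite subgraph large enough to contain all the sets involved.

\begin{lemma}\label{L:circuit}
There is $c>0$ such that for all large $r$ and all $z_0$, with $\bP_G$-probability at least $c$,
the annulus $\{r\le|z-z_0|_\infty\le2r\}$ contains an open circuit around $z_0$.
\end{lemma}

\begin{proof}
Let $D=(-20,20)\times(0,1)$, and consider the harmonic functions
\[
 \phi^+=\sin(\pi z_2)\frac{\cosh\pi z_1}{\cosh20\pi},\qquad
 \phi^-=\sin(\pi z_2)\frac{\sinh\pi z_1}{\sinh20\pi}.
\]
Their Dirichlet energies are $\pi\tanh20\pi$ and $\pi\coth20\pi$. Let $Z^\pm$ be the partition
function of the spins enclosed by $D_N$, with boundary angles $\pi/2-\phi^\pm$ evaluated at the
nearest point of $\partial D$. On the long sides, $\sx=0$. The two boundary conditions differ only
in the sign of $\sx$ on the left side. Thus $Z^-/Z^+$ is the probability, under the first boundary
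condition, that $\omega$ does not connect the short sides.

As $\phi^\pm$ has a harmonic conjugate, $\|\curl\nabla\phi^\pm\|_*=\|\nabla\phi^\pm\|$.
By~\eqref{eq:fourier} and Proposition~\ref{P:GFF},
\[
 Z^-/Z^+\to\exp\big(-\tfrac12\pi\varrho(\coth20\pi-\tanh20\pi)\big)<1 .
\]
Let $S$ be the set of boundary vertices on the short sides, and $K$ the set of enclosed vertices
with $|v_1|\le19N$. Let $\mathcal A$ be the event that an open path in $K$ joins $\{v_1\le-18N\}$
to $\{v_1\ge18N\}$. By the above and Lemma~\ref{L:FKG}, $\bP_G^S(\mathcal A)\ge c$. The sets $K$
and $S$ are at distance of order $N$, so~\eqref{eq:bare} bounds the constant $\eps$ of
Lemma~\ref{L:mix}. Hence $\bP_G(\mathcal A)\ge c$.

The same proof applies to vertical rectangles. Take $N=\lfloor r/10\rfloor$, and combine four
crossings using positive association and planarity.
\end{proof}

\begin{proposition}\label{P:lower}
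If $\varrho>0$, then
$\langle\sigma_a\bar\sigma_b\rangle_{\Gamma,\beta}\ge|a-b|^{-1/(2\pi\varrho)-o(1)}$.
\end{proposition}

\begin{proof}
Take $S$ and $\Phi$ as in Section~\ref{sec:annulus}. Rotating the inner part of $S$ by $\pi$ flips
the sign of $\sx$ there. By~\eqref{eq:fourier}, the two parts of $S$ are therefore disconnected in
$\omega$ with $\bP_G^S$-probability $\E_G^S[(-1)^\Phi]$. They are thus connected with probability
at least $2\PP_G^S(\Phi=1)$. For large $L$, we have $\PP_G^S(\Phi=0)\ge1/2$ by~\eqref{eq:bare}.

Apply Lemma~\ref{L:mix} with $K=\{3N\le|v|_\infty\le LN/2\}$. By~\eqref{eq:bare}, $\eps$ is bounded
independently of $L$. Proposition~\ref{P:annulus} then gives, for $N\ge N_0(L)$,
\[
 \bP_G\big(\omega\text{ crosses }\{4N\le|z|_\infty\le LN/4\}\big)\ge cL^{-1/(4\pi\varrho)},
\]
where $c$ does not depend on $L$. The same holds around any centre.

Let $L$ be a large multiple of $64$, and let $N_j=(L/64)^jN_0$. Around $a$, ask for these crossings
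at all scales $N_j\le10|a-b|$, for circuits between the radii $5N_j$ and $10N_j$, and for all edges
within distance $20N_0$ to be open. Ask for the same around $b$, and for one circuit around both
points at scale $2|a-b|$. Together these events connect $a$ to $b$. By Lemma~\ref{L:circuit} and
positive association,
\[
 \bP_G(a\leftrightarrow b)\ge c_L\big(cL^{-1/(4\pi\varrho)}\big)^{2\log|a-b|/\log(L/64)} .
\]
By~\eqref{eq:ES} and positive association,
$\langle\sigma_a\bar\sigma_b\rangle_{G,\beta}\ge2(2/\pi)^2\,\bP_G(a\leftrightarrow b)$. The claim
follows since $L$ is arbitrarily large.
\end{proof}

\subsection{Dependence on the temperature}
Our last ingredient uses the two-coloured currents of~\cite{vEL}.

\begin{lemma}\label{L:diff}
Let $V(\beta)$ be the variance of $(n,A)$ under $\PP_G^S$. Then
\[
 V(\beta)^2\le\beta^2\,V'(\beta)\sum_eJ_eA_e^2 .
\]
\end{lemma}

\begin{proof}
Expand each Bessel function in its power series. A current then becomes a collection of arrows,
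and $k$ arrows along $e$ in a given direction have weight $(b_e/2)^k/k!$. Let $\mathcal N$ be the
total number of arrows and $X=(n,A)$. Then $\beta V'$ is the covariance of $\mathcal N$ and $X^2$.
The mean number of arrows on $e=vv'$ is $b_e\langle\cos(\theta_v-\theta_{v'})\rangle\le b_e$.

Superpose two independent samples, one red and one blue, and label the arrows on each edge in a
uniformly random order. Let $\mathcal M$ be the underlying multigraph. For an edge $i$ of
$\mathcal M$, let $\tau_i=\pm1$ be its direction. Set $\tilde\tau_i=\tau_i$ if $i$ is red, and
$\tilde\tau_i=-\tau_i$ if it is blue. The weight of a configuration depends only on $\mathcal M$.
Both colours are divergence-free off $S$ if and only if $\tau$ and $\tilde\tau$ are. So given
$\mathcal M$, the orientations $\tau$ and $\tilde\tau$ are independent and have the same law.

The sum and the difference of the two copies of $X$ are $U=\sum_iA_i\tau_i$ and
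$\tilde U=\sum_iA_i\tilde\tau_i$. The difference of the two copies of $\mathcal N$ is
$\sum_i\tau_i\tilde\tau_i$. With $r_i=\E[\tau_iU\mid\mathcal M]$, we obtain
\[
 2\beta V'=\E\Big[\sum_i\tau_i\tilde\tau_i\,U\tilde U\Big]=\E\Big[\sum_ir_i^2\Big],\qquad
 2V=\E[U^2]=\E\Big[\sum_iA_ir_i\Big].
\]
Since $\E[\sum_iA_i^2]\le2\beta\sum_eJ_eA_e^2$, the claim follows from the Cauchy--Schwarz
inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
If $\varrho(\beta)>0$, then the conclusions of $(ii)$ hold by Corollary~\ref{C:upper} and
Propositions~\ref{P:jump} and~\ref{P:lower}.

If $\varrho(\beta)=0$, then by Corollary~\ref{C:upper} the two-point function decays faster than
any power. We now argue as in~\cite{vEL}. For a large ball $G$ around any vertex $a$, we have
$\sum_{v\in\partial G}\langle\sigma_a\bar\sigma_v\rangle_{G,\beta}<1$. By continuity and
periodicity, this persists for slightly larger $\beta$. For $b\notin G$, the Lieb--Rivasseau
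inequality~\cite{Lieb,Riv} states that
\[
 \langle\sigma_a\bar\sigma_b\rangle_{\Gamma,\beta}\le
 \sum_{v\in\partial G}\langle\sigma_a\bar\sigma_v\rangle_{G,\beta}
 \langle\sigma_v\bar\sigma_b\rangle_{\Gamma,\beta}.
\]
Iterating it gives exponential decay at $\beta$ and slightly above.

Hence $\varrho(\beta)=0$ exactly when the decay is exponential. By the Ginibre inequality, this
happens on an open interval $(0,\beta_c)$. The criterion above holds for small $\beta$, so
$\beta_c>0$. On every doubly periodic planar graph with constant couplings, exponential decay fails
for large $\beta$, by~\cite[Section~5]{vEL}. Comparing $J$ with its minimum gives $\beta_c<\infty$.
This proves $(i)$ and $(ii)$.

For $(iii)$, choose coordinates in which the form defining $\kappa$ is $\kappa|p|^2$. Let
$\beta_c\le\beta<\beta'$ and $t=\kappa^{-1}(1/\beta-1/\beta')$. Integrate Lemma~\ref{L:diff} for
$X_N(p)$ on $T_N$, and let $N\to\infty$. For every unit vector $p$, this gives
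\[
 \frac1{p\cdot\rho(\beta)p}\ge\frac1{p\cdot\rho(\beta')p}+t .
\]
Apply this to orthonormal eigenvectors of $\rho(\beta')$, with eigenvalues $\rho_1,\rho_2$. The
determinant of $\rho(\beta)$ is at most the product of its diagonal entries in this basis.
Therefore
\[
 \frac1{\varrho(\beta)}\ge\sqrt{\Big(\frac1{\rho_1}+t\Big)\Big(\frac1{\rho_2}+t\Big)}
 \ge\frac1{\varrho(\beta')}+t,
\]
which is the first claim of $(iii)$.

Finally, $I_\cdot(kb)$ is the $k$-fold convolution of $I_\cdot(b)$. A current at $k\beta$ is thus a
sum of $k$ currents at $\beta$, with the divergence constraints imposed only on the sum. Imposing
them on each summand decreases variances and makes the summands independent. Hence
$\rho(k\beta)\ge k\rho(\beta)$, which is the second claim.
\end{proof}

\end{document}
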